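\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}
\title{A linear bound in $c_1^2$ for the fundamental groups\\ of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fundamental group of a complex minimal surface of general type has a presentation of total length at most $Cc_1^2$, where $C$ is an absolute constant. Consequently the order of the torsion group is at most exponential in $c_1^2$. Both rates of growth are optimal. We also deduce that, in each dimension, the fundamental group of a canonically polarized manifold has a presentation of length linear in the canonical volume.
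\end{abstract}

\section{Introduction}

The invariants $c_1^2$ and $\chi$ of a minimal surface of general type do not determine its fundamental group, or even its torsion group, but they restrict both. When $c_1^2/\chi$ is small the restriction is severe. Murakami \cite{Mur} proves that on the line $c_1^2=2\chi-1$ the torsion group is trivial for $\chi\ge5$, and Mendes Lopes and Pardini \cite{MP} describe the algebraic fundamental group for $c_1^2<3\chi$. Such results come from the canonical maps of unramified covers, and the method needs a small slope. The question behind them makes sense for every surface: in terms of $c_1^2$, how large can the torsion group be, and how complicated can the fundamental group be?

A Lefschetz pencil gives a presentation with $O(c_1^2)$ generators and $O(c_1^2)$ relators. It does not control the lengths of the relators, so it gives no bound for the torsion. Explicit bounds for torsion were found by Kweon \cite{Kw} and by Kweon and Venkatesh \cite{KV}, who point out the same difficulty with Morse theory. Recently Gu \cite{Gu} bounded the torsion of the N\'eron--Severi group by $(768g^5(g+2))^g$, where $g$ is the sectional genus of a very ample divisor. For a surface with ample canonical class this gives $\exp O(c_1^2\log 2c_1^2)$.

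For locally symmetric manifolds, with some low-dimensional exceptions, Gelander \cite{Ge} showed that the fundamental group has a presentation of length linear in the volume. See also Bader--Gelander--Sauer \cite{BGS} and Fr\c{a}czyk--Hurtado--Raimbault \cite{FHR}. These works depend on non-positive sectional curvature. In this paper we prove the linear bound for all minimal surfaces of general type (Theorem \ref{thm:main}), and hence for all canonically polarized manifolds (Theorem \ref{thm:higher}).

The proof has three parts. First we embed the canonical model so that every ball of radius one contains a bounded volume. This is a weak form of the balanced embeddings of Zhang \cite{Zh}, suggested by Mumford's bound for the multiplicities of a Chow semistable variety \cite{Mum}. Next we construct a pencil whose members have bounded topology in every small ball. Here we use sums of peak sections, as Donaldson does \cite{Do}, and choose the coefficients by the Lov\'asz local lemma. The only unbounded data left are the exponents of Dehn twists about thin necks of the members. Writing each exponent in binary would lose a logarithm. We show instead, by an energy estimate, that the twisting of a neck is bounded by the size of the connected family of necks to which it belongs. One table of powers then serves the whole family.

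Section \ref{s:statement} states the results and reduces them to Theorem \ref{thm:main}. Sections \ref{s:embedding} and \ref{s:pencil} construct the embedding and the pencil. Section \ref{s:blocks} describes the pencil locally, Section \ref{s:twist} bounds the twisting, and Section \ref{s:presentation} assembles the presentation. A proposition on linear subsystems is proved in the Appendix.

\medskip
{\sc Notation and Terminology}

We work over $\mathbb{C}$. The length of a presentation is the number of generators plus the sum of the lengths of the relators, and $\ell(\Gamma)$ is the least length of a presentation of a group $\Gamma$. We write $\Tors(X)$ for the torsion part of $H_1(X,\mathbb{Z})$. It is isomorphic to that of the N\'eron--Severi group, and for a regular surface to that of the Picard group.

The symbol $O(\cdot)$ and the words \emph{bounded}, \emph{constant} and \emph{finite list} refer to bounds independent of the surface. Points of the projective space of a Hermitian vector space are represented by unit vectors, and $\dist(x,x')=\arccos|\ip{x}{x'}|$. The annulus $1<|w|<e^M$ has modulus $M$. The Dehn twist about $\gamma$ is $T_\gamma$.

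\section{Statement of the main theorem}\label{s:statement}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every minimal surface $X$ of general type satisfies $\ell(\pi_1(X))\le C\,c_1^2(X)$.
\end{theorem}

\begin{theorem}\label{thm:higher}
Let $X$ be a smooth projective variety of dimension $n\ge2$, and $A$ a very ample divisor on it. With the same constant $C$,
\[
\ell(\pi_1(X))\le 11\,C\,(K_X+(n+2)A)^2A^{n-2}.
\]
If $K_X$ is ample, then $\ell(\pi_1(X))\le C_nK_X^n$, where $C_n$ depends only on $n$.
\end{theorem}

\begin{theorem}\label{thm:torsion}
Every minimal surface $X$ of general type satisfies $\sharp\Tors(X)\le2^{Cc_1^2}$. The surfaces with $c_1^2\le y$ have at most $(y+1)^{O(y)}$ fundamental groups up to isomorphism.
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} is optimal up to the value of $C$, which we do not compute. A presentation of $\Gamma$ has at least $b_2(\Gamma)$ relators. Hence $\ell(\pi_1)\ge c_1^2/2$ for a product of two curves of genus at least $2$.
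\end{remark}

\begin{remark}
The exponential growth of the torsion is attained. Take a hyperelliptic curve of genus $g\ge 2$ and a curve of genus $3$ with a free involution, and divide their product by the diagonal involution. The quotient has $c_1^2=8(g-1)$ and $b_1=4$. It is fibred over $\PP^1$ with $2g+2$ double fibres, so $H_1$ maps onto $(\mathbb{Z}/2)^{2g+1}$. Thus $\sharp\Tors\ge2^{c_1^2/4-1}$.
\end{remark}

\begin{proof}[Proof of Theorems \ref{thm:higher} and \ref{thm:torsion} from Theorem \ref{thm:main}]
Let $S$ be the intersection of $n-2$ general members of $|A|$, and put $N=K_S+4A$. Then $N-A$ is nef. Let $S'\subset S\times\PP^1$ be a smooth divisor of class $(4A,3)$. By the Lefschetz theorem $\pi_1(S')\simeq\pi_1(X)$. The canonical class of $S'$ is the restriction of the ample class $(N,1)$, and $K_{S'}^2=3N^2+8NA\le11N^2$. This proves the first inequality. The second follows because $m_nK_X$ is very ample for some $m_n$ depending only on $n$ \cite{De}.

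The order of $\Tors(X)$ divides a non-zero minor of the abelianized relation matrix. So it is at most the product of the lengths of the relators, which is at most $2^{\ell}$. Finally, there are $(y+1)^{O(y)}$ presentations of length $O(y)$.
\end{proof}

From now on $X$ is a minimal surface of general type, $\kappa=c_1^2(X)$, and $Z$ is the canonical model, with canonical divisor $K$. Its singularities are $O(\kappa)$ rational double points, and $\pi_1(Z)\simeq\pi_1(X)$. By Bombieri \cite{Bo}, $mK$ is very ample for $m\ge5$. It has no higher cohomology for $m\ge2$.

\section{An embedding of bounded local volume}\label{s:embedding}

Put $V=H^0(20K)$ and embed $Z$ in the space $\PP(V^*)$ of lines in $V^*$. Let $\hat Z$ be the Nash blowing-up. It is the closure of the set of pairs $\xi=(x,T)$, where $x$ is a smooth point and $T\subset V^*$ is the $3$-dimensional tangent space at $x$ to the cone over $Z$. We embed $\hat Z$ in $\PP(V^*\otimes\Lambda^3V^*)$. The next proposition is proved in the Appendix.

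\begin{proposition}\label{prop:subsystem}
Let $V'\subset V$ be a subspace of codimension $k$.

{\rm i)} In the degree $j$ part of the homogeneous coordinate ring of $\hat Z$, the products of $j$ elements of $V'\otimes\Lambda^3V'$ span a subspace of codimension at most $O(k)j^2+o(j^2)$ as $j\to\infty$.

{\rm ii)} The base locus of $V'$ contains $O(k)$ singular points of $Z$.
\end{proposition}

A Hermitian form on $V^*$ gives $\hat Z$ a Fubini--Study distance and a volume measure $\mu$, which we normalize to have mass $\deg\hat Z$.

\begin{proposition}\label{prop:moment}
There is a Hermitian form on $V^*$ such that every unit vector $a$ satisfies
\begin{equation}\label{eq:moment}
\int_{\hat Z}|\ip{x}{a}|^2\,d\mu+\sum_{x\in\operatorname{Sing}Z}|\ip{x}{a}|^2=O(1).
\end{equation}
\end{proposition}

\begin{proof}
We recall three facts on the suitably normalized logarithm $\Psi$ of the Chow norm of a projective surface, viewed as a function of the Hermitian form $h$ on the ambient vector space (\cite{Zh}, \cite{PS}, \cite[Section 2]{Mum}).
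\begin{itemize}
\item It is convex along each geodesic $h(e^{s\Lambda}\cdot,\cdot)$, where $\Lambda$ is self-adjoint.
\item Its derivative at $s=0$ is $\int\ip{\Lambda\xi}{\xi}\,d\mu$.
\item Along $\sum e^{-sw_i}|\xi_i|^2$ its slope tends to $-\lim 2w(j)/j^3$. Here $w(j)$ is the least total weight of a monomial basis of the degree $j$ part of the coordinate ring.
\end{itemize}
A geodesic of forms on $V^*$ induces one on $V^*\otimes\Lambda^3V^*$. Fix a form $h_0$ on $V^*$ and a vector $\tilde x$ over each singular point. For $h\le h_0$ put
\[
\Phi(h)=\Psi(h)+\sum\log h(\tilde x,\tilde x)-C_1\log\det h .
\]

The set $\{h\le h_0\}$ is the union of the rays $\sum e^{-sw_i}|\sigma_i|^2$, $s\ge0$, where $(\sigma_i)$ is an orthonormal basis of $V$, $w_i\ge0$ and $\sum w_i=1$. Fix a ray. Let $V_\lambda$ be the span of the $\sigma_i$ with $w_i\le\lambda$, and $k(\lambda)$ its codimension. Then $\int_0^\infty k(\lambda)\,d\lambda=1$.

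The number $w(j)$ is the integral over $u\ge0$ of the codimension of the span of the monomials of weight at most $u$. Monomials of degree $j$ coming from $V_\lambda\otimes\Lambda^3V_\lambda$ have weight at most $4j\lambda$. So i) of Proposition \ref{prop:subsystem} gives $\lim w(j)/j^3=O(1)$. The limiting slope of $\log h(\tilde x,\tilde x)$ is minus the length of the set of $\lambda\ge 0$ for which $x$ is a base point of $V_\lambda$. By ii), these lengths have a bounded sum.

Hence, for a large constant $C_1$, the function $\Phi$ tends to $+\infty$ along every ray. By convexity and the compactness of the set of rays, it attains a minimum at some $h$. Let $\Lambda$ be the $h$-orthogonal projection onto $a$. The forms $h(e^{-s\Lambda}\cdot,\cdot)$ with $s\ge0$ are at most $h_0$, so the derivative of $\Phi$ in this direction is non-negative. This derivative is $C_1$ minus the left side of (\ref{eq:moment}) minus $\int|\mathrm{pr}_Ta|^2d\mu$.
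\end{proof}

We fix this form. Lelong's mean value inequality on an analytic subset of a ball does not depend on the dimension of the ball. Apply it to $\ip{x'}{a}/\ip{x'}{x}$ in the affine chart centred at $\xi=(x,T)$. For $\rho\le1/10$ we get
\begin{equation}\label{eq:mean}
|\ip{x}{a}|^2\le O(\rho^{-4})\int_{B(\xi,\rho)}|\ip{x'}{a}|^2\,d\mu .
\end{equation}
By (\ref{eq:moment}), the part of $\hat Z$ over a ball of radius $1$ in $\PP(V^*)$ has bounded volume, and this ball contains $O(1)$ singular points of $Z$. By (\ref{eq:moment}) and (\ref{eq:mean}), a $\rho$-separated subset $\{(x_i,T_i)\}$ of $\hat Z$ satisfies
\begin{equation}\label{eq:bessel}
\sum_i|\ip{x_i}{a}|^2=O(\rho^{-4})\qquad(|a|=1).
\end{equation}
In particular it has $O(\rho^{-4})$ points over any ball of radius $1$.

\section{A pencil of bounded local degree}\label{s:pencil}

Let $\pi=(s_0:s_1:s_2):Z\to\PP^2$ be a finite morphism, unramified over $(0:0:1)$. Blowing up this point and its preimages, we get a finite morphism $\pi:Y\to\varSigma_1$ onto the Hirzebruch surface, and a fibration $f=(s_0:s_1):Y\to\PP^1$ with fibres $F_t$. Let $R\subset Y$ be the ramification curve of $\pi$; it contains the singular points. A \emph{special point} is a singular point of $Y$ or a critical point of $f$. Its image in $\PP^1$ is a \emph{special value}, and other values are \emph{regular}.

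\begin{proposition}\label{prop:pencil}
There are constants $d$ and $\rho_0>0$ for which $\pi$ can be chosen of degree $O(\kappa)$ with the following properties.

{\rm i)} Let $W\subset Y$ be connected, with $\pi(W)$ of diameter at most $\rho_0$. Then $W$ contains at most $d$ points of any fibre of $\pi$, at most $d$ points of any $R\cap F_t$, and at most $d$ special points.

{\rm ii)} If $W\subset R$ is connected and $f(W)$ has diameter at most $\tau\le\rho_0$, then $\pi(W)$ has diameter $O(\tau^{1/d})$.

{\rm iii)} The distance from $\pi(R)$ to the negative section is at least $\rho_0$.
\end{proposition}

\begin{proof}
We shall choose an integer $m\ge12$, then a small $\delta$, and then a small $\rho$. Until $\rho$ is fixed, implied constants may depend on $m$ and $\delta$ but not on $\rho$.

\emph{Step 1: random sections.} Let $\{\xi_i=(x_i,T_i)\}$ be a maximal $\delta$-separated subset of $\hat Z$. Choose an orthonormal basis $e_{i0}=x_i,e_{i1},e_{i2}$ of $T_i$. Put
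\[
s_\beta(x)=\sum_{i,\alpha}c_{\beta i\alpha}\ip{x}{x_i}^m\ip{x}{e_{i\alpha}}\qquad(\beta=0,1,2),
\]
where the coefficients are independent and uniform in the unit disc. By (\ref{eq:bessel}), these polynomials and all their partial sums are bounded on the unit ball of $V^*$. By Cauchy's inequality, so are their first and second derivatives.

For $\xi=(x,T)$ and an orthonormal basis $e_0=x,e_1,e_2$ of $T$, let $Q(\xi)$ be the matrix $(ds_\beta(x)e_\alpha)$, and put $J=\det Q$. The first column of $Q$ is $(m+1)s(x)$, where $s=(s_0,s_1,s_2)$. For a unit vector $\lambda\in\mathbb{C}^2$ put $s_\lambda=\lambda_0s_0+\lambda_1s_1$.

Let $B_j\subset\hat Z$ be the set where $\dist(x,x_j)\le1/2$. For $\nu=1,\dots,6$ choose $r_{j\nu}\in[\nu/20,\nu/20+1/40]$ so that the \emph{shell} $\{\dist(x,x_j)=r_{j\nu}\}\subset\hat Z$ is covered by $O(\rho^{-3})$ balls of radius $2\rho$ centred on it. This is possible by averaging over the radius, since $B_j$ has a $\rho$-net of $O(\rho^{-4})$ points. We want the following for every $j$.
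\begin{enumerate}
\item[(a)] $|s_0|+|s_1|+|J|\ge\rho$ on $B_j$.
\item[(b)] For each $q\in\PP^2$, $|s\wedge q|\ge\rho$ on at least one of the six shells.
\item[(c)] For each $\lambda$, $|s_\lambda|+|J|\ge\rho$ on at least one of the six shells.
\item[(d)] For each $\lambda$, the form $ds_\lambda|_T$ has norm at least $\rho$ on the first shell.
\end{enumerate}
The quantities here do not depend on the basis of $T$, and have bounded Lipschitz constants in $\xi$, $q$ and $\lambda$.

\emph{Step 2: truncation.} Put $a_{ij}=\sup_{B_j}|\ip{x}{x_i}|$. By (\ref{eq:mean}), $a_{ij}^2$ is at most a constant times the integral of $|\ip{x}{x_i}|^2$ over $\{\dist(x,x_j)\le3/5\}$. These sets have bounded volume and bounded overlap. So (\ref{eq:bessel}) and (\ref{eq:moment}) give
\[
\sum_ia_{ij}^2=O(1),\qquad\sum_ja_{ij}^2=O(1).
\]
Let $s^{(j)}$ be the partial sum over the $i$ with $a_{ij}\ge\rho^{1/8}$. The omitted terms change $Q$ on $B_j$ by $O(\rho^{(m-3)/8})$, which is $o(\rho)$. Let $\mathcal{E}_j$ be the event that $s^{(j)}$ violates one of (a)--(d) for the index $j$, with $3\rho$ in place of $\rho$. It involves $O(\rho^{-1/4})$ indices $i$, and each $i$ occurs in $O(\rho^{-1/4})$ events. Thus $\mathcal{E}_j$ is independent of the family of all but $O(\rho^{-1/2})$ of the other events.

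\emph{Step 3: the probability of $\mathcal{E}_j$.} Take one point $\eta_\nu$ on each shell, and a net point $\xi_{i(\nu)}$ within $\delta$ of it. Use at $\eta_\nu$ a basis close to that at $\xi_{i(\nu)}$. Fix all coefficients except those belonging to these six net points. The six matrices $Q(\eta_\nu)$ of $s^{(j)}$ are affine functions of the remaining coefficients. The diagonal blocks of the linear part tend to $\operatorname{diag}(m+1,1,1)$ as $\delta\to0$. The other entries are at most $(m+1)\cos^{m-1}(1/50)$. For $m$ large and then $\delta$ small, the linear part therefore has a bounded inverse, and the six matrices have a bounded joint density. The same holds for the matrix at a single point of $B_j$.

Among bounded matrices, the conditions $s\wedge q=O(\rho)$ and $ds_\lambda|_T=O(\rho)$ define sets of volume $O(\rho^4)$ and $O(\rho^6)$. The determinant is affine in the last entry of the first column, and its coefficient is a $2\times2$ minor $D$ of the other columns. So $J=O(\rho)$ confines this entry to a set of area $O((\rho/|D|)^{3/2})$. The function $|D|^{-3/2}$ is locally integrable. Hence $|s_\lambda|+|J|=O(\rho)$ defines a set of volume $O(\rho^{7/2})$, and $|s_0|+|s_1|+|J|=O(\rho)$ one of volume $O(\rho^{11/2})$.

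Now sum over the nets of points and over $\rho$-nets of $q$ and $\lambda$. Up to constants, the probabilities of violating (a)--(d) are at most
\[
\rho^{-4}\rho^{11/2},\qquad\rho^{-4}(\rho^{-3}\rho^{4})^6,\qquad\rho^{-2}(\rho^{-3}\rho^{7/2})^6,\qquad\rho^{-2}\rho^{-3}\rho^6 .
\]
So $\mathcal{E}_j$ has probability $O(\rho)$.

The local lemma \cite{EL} says that finitely many events of probability at most $p$, each independent of all but $N$ others, can be avoided simultaneously if $4pN\le1$. It applies for a small constant $\rho$, which we now fix. We obtain (a)--(d) with $2\rho$ in place of $\rho$. We then perturb $s$ slightly, so that (a)--(d) hold and two general position conditions are met: $ds_\lambda|_T$ has finitely many zeros on $\hat Z\times\PP^1$, and $J$ vanishes on no curve contracted by $\hat Z\to Z$.

\emph{Step 4: conclusion.} Since $J=O(|s|)$, condition (a) bounds $|s|$ from below. Thus $\pi$ is a finite Lipschitz morphism of degree $400(m+1)^2\kappa$. The curve $R$ is the image of $\{J=0\}$, so (a) gives iii).

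Consider a holomorphic section, with isolated zeros, of a Hermitian bundle of rank $e$ over a compact region in an $e$-dimensional variety. Suppose that its norm is at least $\rho/2$ on the boundary, and that its covariant derivative and the curvature are bounded. Pulling back a Thom form supported in the disc bundle of radius $\rho/2$, we see that the number of zeros is at most a constant times the volume. We apply this to three sections.
\begin{itemize}
\item The section $s\wedge q$, for general $q$, inside a shell given by (b). Since $\pi$ is open, the resulting bound for its fibres holds for all $q$.
\item The section $(s_\lambda,J)$, inside a shell given by (c). Its zeros are isolated. Otherwise their image would contain a complete curve, and this curve would cross all six shells around a net point near it.
\item The section $ds_\lambda|_T$, on the product of $\PP^1$ and the inside of the first shell.
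\end{itemize}
The bundles are built from tautological ones, so their curvatures are bounded independently of $\dim V$. We conclude that each ball $\{\dist(x,x_j)\le\delta\}$ contains $O(1)$ points of each of the three kinds in i). By (b), a set $W$ as in i) cannot cross all the shells around a net point near it, if $\rho_0$ is small. So its image in $Z$ is covered by $O(1)$ such balls. This proves i).

For ii), take $x_j$ within $\delta$ of a point of $W$, and $\lambda$ with $s_\lambda=0$ at that point. Over a disc of constant radius in $\PP^1$, the curve $R$ misses the shell given by (c). Its part inside this shell is finite over the disc, with at most $d$ sheets if we increase $d$. On this part, the values of $\ip{x}{a}/\ip{x}{x_j}$ are the roots of a monic polynomial of degree at most $d$ with bounded holomorphic coefficients. So this function oscillates by $O(\tau^{1/d})$ on $W$, uniformly in the unit vector $a$. As $\pi$ is Lipschitz, ii) follows.
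\end{proof}

\section{The blocks and their necks}\label{s:blocks}

We choose small constants $r$, $r'$ and $\tau$ in this order, with $4^dr\ll\rho_0$, $4^dr'\ll r$ and $\tau^{1/d}\ll r'$. For $v\in\PP^1$ let $D_v$ be the open disc of radius $\tau$ about $v$, and $nD_v$ that of radius $n\tau$. After a unitary change of $(s_0,s_1)$ the point $v$ is $t=0$, where $t=s_1/s_0$. The function $z=s_2/s_0$ then identifies the part of $\varSigma_1$ over $10D_v$ with $10D_v\times\PP^1$. A path along which $z$ is constant is \emph{horizontal}. On a common fibre, two such coordinates $z$ give nearly the same spherical metric.

\subsection{The blocks}

\begin{lemma}\label{lm:blocks}
For each $v$ there is a family of disjoint subsets of $Y$, called blocks, with the following properties. Each block meets $R$, and is a connected component of $\pi^{-1}(10D_v\times\Delta)$, where $\Delta$ is a closed disc from a finite list, of radius between $r$ and $4^dr$. Each point of $R$ over $10D_v$ lies in a block, and its coordinate $z$ is at distance at least $r/2$ from $\partial\Delta$. The same holds with $r'$ in place of $r$.
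\end{lemma}

\begin{proof}
Each connected component of $R$ over $10D_v$ maps onto $10D_v$. On it $z$ varies by less than $r'/100$, by Proposition \ref{prop:pencil} ii). Take a disc $\Delta$ of radius $r$ centred at a nearby point of a fixed $r/100$-net, and the component of $\pi^{-1}(10D_v\times\Delta)$ containing the given component of $R$.

Whenever two of our sets meet, multiply the radius of the larger disc by $4$, and replace both sets by the component over the new disc that contains them. A set made from $j$ components of $R$ has radius at most $4^{j-1}r$. By Proposition \ref{prop:pencil} i), $j$ never exceeds $d$. The process ends with the required family.
\end{proof}

We fix $O(1)$ \emph{centres} $v$, in general position with respect to the special values, such that the discs $D_v$ cover $\PP^1$. A block will mean a block of size $r$ belonging to a centre.

There are $O(\kappa)$ blocks, since $\deg\pi=O(\kappa)$. By Proposition \ref{prop:pencil}, each meets $O(1)$ others, contains at most $d$ special points, and misses the exceptional curves of $Y\to Z$. Horizontal paths trivialize $f$ over $10D_v$ outside the interiors of the blocks of $v$.

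Let $S_t$ be the fibre of a block over $t$. Every component of $S_t$ meets the boundary, where the family is trivial. So a disconnected smooth fibre would disconnect the block minus its singular fibres. This is impossible because $Y$ is normal. Thus $S_t$ is connected.

Identify $\Delta$ with the unit disc by a M\"obius map, and label the points over $z=1$. Each smooth $S_t$ is then a point of one fixed semialgebraic family $\cH$. It consists of the labelled connected covers of the unit disc with degree at most $d$, total ramification at most $d^2$, and branch points in a fixed smaller disc. By Hardt's triviality theorem \cite[Chapter 9]{vdD}, $\cH$ has a finite partition into connected pieces over which the family is semialgebraically trivial, compatibly with the parametrization of the boundary. We fix these trivializations and call them the \emph{markings}.

A path in a fibre is \emph{short} if it consists of $O(1)$ arcs, each projecting homeomorphically to a semialgebraic arc of bounded complexity in the $z$-sphere. Apply Hardt's theorem to the family of all such paths. It shows that in the markings, short paths between given boundary points, and likewise short loops, fall into a finite list of homotopy classes. Conversely, the classes in any finite list have short representatives.

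\subsection{Transport inside a block}

Blocks whose smooth fibres are discs will need no attention, so assume that $S\in\cH$ is not a disc. Cap each boundary circle with a cyclic cover of $\{|z|\ge1\}$. From each cap remove the pole and one point over $z=2$, chosen by means of the labels. We get a punctured hyperbolic surface $S^*$. The mapping class group of $S$ relative to its boundary injects into that of $S^*$ \cite[Theorem 3.18]{FM}. If $S$ is an annulus this is clear directly.

For an essential non-peripheral simple closed curve $\gamma$ in $S^*$, let $M(\gamma)$ be the largest modulus of an annulus homotopic to $\gamma$.

\begin{lemma}\label{lm:tiny}
For each constant $\varepsilon>0$ there is a constant $M_0$ with the following property. If $M(\gamma)> M_0$, then $\gamma$ is homotopic to an annulus of modulus at least $M(\gamma)-M_0$, which lies in a ramified component of the preimage of a disc of radius $\varepsilon$ in the $z$-plane.
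\end{lemma}

\begin{proof}
A punctured cap is an essential pair of pants. By the Schwarz lemma, two non-commuting loops of bounded hyperbolic length pass through each point over $|z|=3$. So the injectivity radius is bounded below at these points.

For a small constant threshold, the thin collar of $\gamma$ therefore misses these circles, and $|z|<3$ on it. Its modulus is $M(\gamma)-O(1)$. After we remove a bounded modulus at each end, the bounded function $z$ oscillates by less than $\varepsilon$. If the component were unramified, $\gamma$ would bound a disc with at most one puncture.
\end{proof}

We take $\varepsilon$ so small that these annuli lie in $S$ and, for a block, that these discs have spherical radius less than $r'/100$.

We use the standard local description of the compactified moduli space $\overline M_{g,n}$ of the surfaces $S^*$ (\cite{HK}, \cite{Wo}). Only finitely many pairs $(g,n)$ occur. This space is covered by finitely many open sets $\Omega/G$. Here $\Omega$ is a small relatively compact subanalytic neighbourhood in the Kuranishi space of a stable pointed curve, and $G$ is the automorphism group of that curve. Its nodes are smoothed as $xy=q_i$, with vanishing curves $\gamma_i$, and the following hold.
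\begin{enumerate}
\item[(K1)] The monodromy of a loop in $\Omega\setminus\{\prod q_i=0\}$ is $\prod T_{\gamma_i}^{n_i}$, where $n_i$ is the winding number of $q_i$.
\item[(K2)] $M(\gamma_i)=-\log|q_i|+O(1)$, and $M(\gamma)=O(1)$ for all other curves $\gamma$.
\end{enumerate}
We take each $\Omega$ so small that $-\log|q_i|\ge1$ and $M(\gamma_i)> M_0$ on it. By Lemma \ref{lm:tiny}, the $\gamma_i$ are then curves in $S$.

A \emph{region} $U$ is a disc $\{|t-t_0|<b\}$ or an annulus $\{a<|t-t_0|<b\}$ with $a\ge0$. Let $U^{(j)}$ be obtained by replacing $a$ and $b$ with $2^{-j}a$ and $2^jb$.

\begin{lemma}\label{lm:regions}
Take a block of the centre $v$. Let $\Sigma$ be the image of its special points, and $u:10D_v\setminus\Sigma\to\overline M_{g,n}$ its classifying map. Then $\overline{3D_v}\setminus\Sigma$ is covered by $O(1)$ regions $U$ such that $U^{(4)}$ misses $\Sigma$, has diameter at most $\tau$, and is mapped by $u$ into one of the sets $\Omega/G$.
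\end{lemma}

\begin{proof}
Embed $\overline M_{g,n}$ in a projective space. A holomorphic map from a disc to Teichm\"uller space does not increase distances, and points close in the Teichm\"uller metric are uniformly close in $\overline M_{g,n}$. By Cauchy's inequality, $u$ has a bounded derivative for the hyperbolic metric of its domain. It suffices to make the diameter of $u(U^{(4)})$ less than a Lebesgue number of our cover.

Let $\Lambda$ be a large constant. For $t_0\in\Sigma\cap4D_v$, consider the maximal annuli $\{a<|t-t_0|<b\}$ with $b\le\tau$ that miss $\Sigma$. On $\{\Lambda a<|t-t_0|<b/\Lambda\}$, the hyperbolic area and the lengths of the concentric circles are $O(1/\log\Lambda)$. Lelong's inequality bounds from below the area of a holomorphic curve through the centre of a ball. So the image of each compact concentric subannulus stays close to the two short loops that bound it. Being connected, it has small diameter. We take the regions $\{16\Lambda a<|t-t_0|<b/16\Lambda\}$.

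For each remaining point, the distance to $\Sigma$ is either at least a constant times $\tau$, or comparable to the distance from the nearest point of $\Sigma$ to another one. Since $\sharp\Sigma\le d$, these points are covered by $O(1)$ discs of small hyperbolic diameter.
\end{proof}

Fix these regions, and one set $\Omega/G$ for each. The family gives an unramified $G$-cover of $U^{(4)}$ with a holomorphic map to $\Omega$. A component of this cover is a \emph{sheet}. A \emph{chart} $c$ is a sheet together with an index $i$. It has a curve $\gamma_c=\gamma_i$ in each fibre, a function $q_c=q_i$, and a harmonic function
\[
H_c=-\log|q_c|\ge1 .
\]
There are $O(\kappa)$ charts.

\begin{lemma}\label{lm:transport}
In the markings, the curves $\gamma_i$ belong to a finite list. The transport along a path $\beta$ in a sheet is $\prod T_{\gamma_i}^{k_i}\circ g$, where $g$ belongs to a finite list and $k_i=O(1+|\int_\beta d\arg q_i|)$.
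\end{lemma}

\begin{proof}
Consider the pairs consisting of a point of $\cH$ and a lift of its pointed curve to $\Omega$. They form a globally subanalytic set. Partition it into finitely many connected pieces, each over one piece of $\cH$, on which all the $q_i$ have bounded continuous arguments. On a piece the class of $\gamma_i$ is constant.

For each pair of pieces that can be joined, fix one joining path, with transport $g$. Another path $\beta$ between them differs from it, after we connect the ends inside the pieces, by a loop. The winding number of $q_i$ on this loop is $\frac1{2\pi}\int_\beta d\arg q_i+O(1)$. Now use (K1) and the injectivity of the map of mapping class groups.
\end{proof}

\subsection{The necks}

To compare different centres, take for each regular value $t$ the family of size $r'$ given by Lemma \ref{lm:blocks} with $v=t$. Call its fibres over $t$ the \emph{small surfaces}. If $t\in10D_v$, each small surface lies in the interior of one block of $v$.

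A \emph{neck} over $t$ is an isotopy class $\nu$ of non-contractible simple closed curves in a small surface. Let $M(\nu)$ be the supremum of the moduli of annuli of this class in the small surface.

\begin{lemma}\label{lm:necks}
There is a constant $H_0$ for which the following hold. We call a neck thin if $M(\nu)\ge H_0$.

{\rm i)} At a point $p$ of a chart $c$ over a regular value, $\gamma_c$ represents a unique neck $\nu(p)$, and $|H_c(p)-M(\nu(p))|\le H_0$.

{\rm ii)} Let $\nu$ be a thin neck over $t$, and let $U$ be a region of a block containing $\nu$, with $t\in U^{(4)}$. Then the charts over $U$ have exactly $\sharp G$ points $p$ with $\nu(p)=\nu$.

{\rm iii)} For points $p$, $p'$ of two charts over the same regular value, the condition $\nu(p)=\nu(p')$ is open and closed. Each chart shares necks with $O(1)$ charts.
\end{lemma}

\begin{proof}
Remove the interiors of the small surfaces from a fibre $S$ of a block. Near a new boundary point, what remains maps onto the exterior of a round disc, so $|z|$ has no local maximum there. By the maximum principle every remaining component meets $\partial S$. Hence necks stay non-contractible in $S$, and distinct necks stay non-isotopic. They are non-peripheral in $S^*$, because each cap has two punctures.

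The annulus of Lemma \ref{lm:tiny} lies in the small surface containing the nearby ramification point. Together with (K2), this proves i) and ii).

It also shows that $\nu(p)=\nu(p')$ exactly when this annulus for $p$ lies in the block of $p'$ and is homotopic there to the curve of $p'$. This condition does not depend on the choice of the small surfaces. Near a given value we may therefore use one continuous family of them, and then the condition is locally constant. Finally, charts sharing a neck belong to blocks that meet.
\end{proof}

\section{The twisting of the necks}\label{s:twist}

Let $c$ be a chart with centre $v$ and region $U$. We say that $c$ \emph{carries} the necks $\nu(p)$ for the points $p$ over $U\cap D_v$. Every thin neck is carried by some chart. Two charts are \emph{adjacent} if they carry a common neck, and a connected component of the resulting graph is a \emph{cluster}. The curves of a cluster are freely homotopic in $Y$ up to orientation. The cluster is \emph{null} if they are contractible.

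\begin{proposition}\label{prop:twist}
Let $c$ be a chart of a cluster $\cK$ that is not null. Let $\beta$ be a path in $c$ with ends over regular values in $U\cap D_v$. If $U$ is an annulus, assume that $\beta$ winds $O(1)$ times around it. Then $\int_\beta d\arg q_c=O(\sharp\cK)$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a gradient bound.} A sheet is a disc or an annulus of bounded degree over $U^{(4)}$. Give it the flat metric in which it is a unit disc or a cylinder of circumference $2\pi$. We claim that it suffices to prove $|\nabla H_c|=O(\sharp\cK)$ over $U$ for a disc, and between the circles through the ends of $\beta$ for an annulus.

This is clear for a disc. For an annulus with coordinate $w$, the integral is $-\operatorname{Im}\int_\beta\phi\,dw/w$, where $\phi=2w\,\partial H_c/\partial w$ is holomorphic. The constant Laurent coefficient of $\phi$ is real, so it contributes only through the winding of $\beta$. The other terms have a primitive of size $O(\sup|\phi|)$, by Parseval's identity on the two boundary circles and the convergence of $\sum n^{-2}$.

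Harnack's inequality applies to $H_c$ on the disc, or on each concentric circle, over $U^{(3)}$. Together with the minimum principle it gives a constant $H_1\ge2H_0$ with this property: in any chart, the points over $U^{(3)}$ where $H\ge H_1$ can be joined to one another by paths on which $H> 2H_0$.

Suppose that $H_c<H_1$ at both ends of $\beta$. Then Harnack's inequality and the maximum principle bound $H_c$, and hence $|\nabla H_c|$, on the required set. So we assume that $H_c\ge H_1$ at one end $p_0$.

\emph{Step 2: the family of necks.} Call two thin necks equivalent if they can be joined by a chain of paths in charts, over regular values, along which all necks are thin. Let $\mathcal{N}$ be the class of $\nu(p_0)$. Let $\cA$ be the set of charts having a point $p$ over $U^{(3)}$ with $H(p)\ge H_1$ and $\nu(p)\in\mathcal{N}$. Here and below, $U$, $G$ and $v$ are those of the chart in question. By the choice of $H_1$, in a chart of $\cA$ all the points over regular values in $U^{(3)}$ with $H\ge H_1$ give necks in $\mathcal{N}$.

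By Lemma \ref{lm:necks}, a path of thin necks is locally carried by a single chart. So every chart that carries a neck of $\mathcal{N}$ belongs to $\cK$. Each chart of $\cA$ shares a neck with such a chart. Hence
\[
N:=\sharp\cA=O(\sharp\cK).
\]

Suppose that a chart of $\cA$ is a punctured disc and that $H$ is unbounded at the puncture. Then its curve is the core of annuli of arbitrarily large modulus on which $z$ is bounded. The middle circles have arbitrarily small image under the finite map $\pi$, so they are contractible in $Y$. This is impossible, as $\cK$ is not null. Thus $H$ extends harmonically over each such puncture, and we fill it in.

\emph{Step 3: a partition of unity.} Fix a smooth partition of unity $\{\theta_v\}$ on $\PP^1$, with $\theta_v$ supported in $3D_v$ and bounded below on $2D_v$. For each region choose cutoff functions $\varphi_U$ and $\psi_U$ of bounded Dirichlet integral. The first is $1$ on $U^{(1)}$ and supported in $U^{(2)}$; the second is $1$ on $U^{(2)}$ and supported in $U^{(3)}$. For a punctured disc we count the puncture as a point of these sets. On a chart $e$ put
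\[
\zeta_e=\frac{\theta_v\,\varphi_U}{\sharp G\cdot\sum_{U'}\varphi_{U'}},
\]
where $U'$ runs over the regions of the same block. The Dirichlet integral of $\zeta_e$ is bounded. By Lemma \ref{lm:necks} ii), every thin neck $\nu$ satisfies
\begin{equation}\label{eq:partition}
\sum_{\nu(p)=\nu}\zeta(p)=1,\qquad\sum_{\nu(p)=\nu}\nabla\zeta(p)=0 .
\end{equation}
In this step and the next, gradients and areas are taken on $\PP^1$. All the integrals are conformally invariant.

We need two standard consequences of integration by parts. Since $H_e$ is positive and harmonic,
\begin{equation}\label{eq:low}
\int\psi_U^2|\nabla\log H_e|^2\le4\int|\nabla\psi_U|^2=O(1).
\end{equation}
Next take two charts $e$ and $e'$. By Lemma \ref{lm:necks}, the pairs $(p,p')$ with $\nu(p)=\nu(p')$ form a union of components of their fibre product, minus finitely many points. On this set $H_e-H_{e'}$ is harmonic and at most $2H_0$ in absolute value. The omitted points are removable. Caccioppoli's inequality on this set gives
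\begin{equation}\label{eq:difference}
\int(\psi_U\psi_{U'})^2\,|\nabla(H_e-H_{e'})|^2=O(1).
\end{equation}

\emph{Step 4: the energy estimate.} Put
\[
E(\lambda)=\sum_{e\in\cA}\int_{\lambda\le H_e\le\lambda+1}\zeta_e|\nabla H_e|^2,\qquad E=\sup_\lambda E(\lambda)<\infty .
\]
We claim that $E=O(N)$. For $\lambda\le H_1+2H_0$, (\ref{eq:low}) gives $E(\lambda)=O(N)$. For larger $\lambda$, put $g(x)=\min(1,\max(0,x-\lambda))$ and $\omega=g(H)\nabla H$. Since each $H_e$ is harmonic,
\[
E(\lambda)=-\sum_{e\in\cA}\int\nabla\zeta_e\cdot\omega .
\]

Write the right side as one integral over $\PP^1$, and group the points $p$ according to their necks. If a neck contributes, it belongs to $\mathcal{N}$, and $H\ge\lambda-2H_0\ge H_1$ at every point that represents it. So all the points contributing to (\ref{eq:partition}) lie in charts of $\cA$. The contribution of this neck can therefore be written as
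\[
\sum_p\nabla\zeta(p)\cdot\omega(p)=\sum_{p,p'}\zeta(p')\,\nabla\zeta(p)\cdot(\omega(p)-\omega(p')).
\]
Moreover
\[
|\omega(p)-\omega(p')|\le|\nabla H(p)-\nabla H(p')|+\mathbf{1}_{\{|H(p')-\lambda|\le2H_0+1\}}\,|\nabla H(p')| .
\]

Each chart occurs together with $O(1)$ others. By the Cauchy--Schwarz inequality and (\ref{eq:difference}), the first term contributes $O(N)$. The range of $H(p')$ in the second is covered by $O(1)$ unit intervals, so it contributes $O(\sqrt{NE})$. Thus $E=O(N+\sqrt{NE})$, which proves the claim.

\emph{Step 5: the gradient.} Return to the chart $c$ with its flat metric. Its region meets $D_v$, so $\zeta_c$ is bounded below over $U^{(1)}$. Take a point over $U$ and a disc of constant radius about it lying over $U^{(1)}$. Rescale this disc to radius $1$, and let $o(s)$ be the oscillation of $H_c$ on the concentric disc of radius $s$.

By Step 4 the Dirichlet integral on that disc is $O(N(o(s)+1))$. The interior gradient estimate gives, for $s'<s\le1$,
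\[
o(s')\le O\Bigl(\frac{\sqrt{N(o(s)+1)}}{s-s'}\Bigr)\le\frac{o(s)}8+O\Bigl(\frac N{(s-s')^2}\Bigr).
\]
Iterating over the radii $1-2^{-j}$, we get $o(1/2)=O(N)$. Hence $|\nabla H_c|=O(N)=O(\sharp\cK)$ over $U$, as required.
\end{proof}

\section{The presentation}\label{s:presentation}

{\sc Proof of Theorem \ref{thm:main}.} We present a fundamental groupoid of $Z$ with length $O(\kappa)$. Contracting a spanning tree then gives a presentation of the group.

\emph{Generators.} Fix a semialgebraic triangulation of the $z$-sphere in which $\infty$ is a vertex and every disc of our finite list is a subcomplex. For each centre $v$, lift it to the part of $F_v$ outside the blocks, and extend it over each block with $O(1)$ simplices by means of the marking. This triangulates $F_v$ with $O(\kappa)$ short edges. We view all fibres as curves in $Z$, so that they share the set $\mathcal{B}$ of base points of the pencil. The objects of our groupoid are the vertices of the $F_v$, and the edges are generators.

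A \emph{station} is a block of a centre $v$ together with a regular value $t\in D_v$. For each station that we select, we add $O(1)$ short generators of the fundamental groupoid of $S_t$, based at the boundary vertices. We join their ends horizontally to $F_v$.

A short path $\alpha$ in $F_t$ with ends in $\mathcal{B}$ meets $O(1)$ blocks of $v$, by Proposition \ref{prop:pencil} i). If $t$ is a selected station of each of them, then $\alpha$ is homotopic over $D_v$ to a word $w_v(\alpha)$ of bounded length in the generators. Blocks with disc fibres need no stations, since paths in them can be pushed to the boundary. Note that any point of $F_t$ is joined to $\mathcal{B}$ by a short path, namely a lift of a circular arc ending at $z=\infty$.

We select the following stations, all in general position.
\begin{enumerate}
\item For every block of $v$, the value $v$, and a fixed value $t_{vv'}$ in each non-empty $D_v\cap D_{v'}$.
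\item For every special point of a block over $D_v$, a value very near its image, on the segment from $v$ to that image.
\item For every pair of adjacent charts, choose a neck carried by both, over a value $t$. It has a short representative, by Lemma \ref{lm:transport} and because the inclusions of small surfaces in blocks form a semialgebraic family. Join this loop to $\mathcal{B}$ by a short path. We select $t$ for all blocks of the two centres that the resulting based loop meets.
\item For each station above, $O(1)$ further values on the segment from $v$, so that consecutive ones are joined by a segment within one region.
\end{enumerate}
There are $O(\kappa)$ stations. At each point of a chart $c$ over a station, we introduce a generator $y$ for a based loop representing $\gamma_c$, defined by a word of bounded length. We call these generators the \emph{neck loops}.

\emph{Relations.} We impose four kinds.

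(R1) The boundaries of the triangles of $F_v$, and the expressions of the generators at the station $t=v$ in terms of the edges.

(R2) In each sheet, choose one point over a station, if there is one. Join it to every other such point by a path of bounded winding. For each path, express the generators at either end in terms of those at the other. A power $T_\gamma^k$ inserts $\gamma^{\pm k}$ at each crossing with $\gamma$. So by Lemma \ref{lm:transport} these relations have bounded length, once we introduce $O(1)$ generators $x$ defined by \emph{power relations}
\begin{equation}\label{eq:power}
x=y^k,\qquad y\text{ a neck loop}.
\end{equation}
If $y$ belongs to a cluster $\cK$ that is not null, then $k=O(\sharp\cK)$ by Proposition \ref{prop:twist}.

(R3) At a station of the second kind, we kill the loops in the Milnor fibre of the special point. This fibre is a cover of a small disc, with bounded degree and ramification. It is connected for the same reason as $S_t$. So $O(1)$ short loops suffice.

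(R4) For each $t=t_{vv'}$, the groupoid $\pi_1(F_t,\mathcal{B})$ is generated by $O(\kappa)$ short paths $\alpha$: triangulate $F_t$ as above and join each vertex to $\mathcal{B}$. We impose $w_v(\alpha)=w_{v'}(\alpha)$.

Let us check that this is a presentation. The preimage of a small disc about a special value retracts to the special fibre, which is obtained from a nearby fibre by collapsing the connected Milnor fibres. So over any simply connected open set, the fundamental groupoid is that of a smooth fibre modulo the loops of the Milnor fibres, transported along disjoint paths.

The relations (R2) hold over $D_v$, and they express all station generators in terms of the edges of $F_v$. Thus (R1)--(R3) and (\ref{eq:power}) present the groupoid of $f^{-1}(D_v)$. Now adjoin the exceptional curves to each $f^{-1}(D_v)$. They are simply connected sections, so this changes neither the groupoids of these sets nor those of their intersections. All the intersections of the discs are convex. By van Kampen's theorem, adding (R4) gives the groupoid of $Z$.

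We now have $O(\kappa)$ generators and $O(\kappa)$ relations. All have bounded length except the power relations.

\emph{Removal of the powers.} Two neck loops of one chart, at the ends of a path in (R2), are conjugate up to inversion by a word of bounded length in the generators, the $x$'s included. For adjacent charts, the neck loops at the station of the third kind are bounded conjugates, up to inversion, of $w_v(\alpha)$ and $w_{v'}(\alpha)$ for one based loop $\alpha$. So they too are conjugate, up to inversion, by a word of bounded length. These conjugations connect all the neck loops of a cluster.

Let $\cK$ be a cluster that is not null and has neck loops. Choose a spanning tree of these conjugations, with root $y_0$. For each neck loop $y$ of $\cK$ introduce a generator $u_y$. It is trivial at the root, and otherwise it is defined as the product of the conjugating word and the generator for the parent of $y$. Then
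\begin{equation}\label{eq:conj}
y=u_yy_0^{\pm1}u_y^{-1}
\end{equation}
holds in the groupoid, and we add it as a relation. Next introduce a table of generators $x_j$, for $0\le j\le O(\sharp\cK)$, with relations $x_0=1$ and $x_{j+1}=x_jy_0$. In the presence of these relations and (\ref{eq:conj}), the relation (\ref{eq:power}) is equivalent to
\[
x=u_y\,x_{|k|}^{\pm1}\,u_y^{-1},
\]
and we replace it by this one. For a null cluster, we add the true relation $y=1$ and replace (\ref{eq:power}) by $x=1$.

These are Tietze transformations, and every relation now has bounded length. The tables have total size $O(\sum\sharp\cK)=O(\kappa)$, since the clusters partition the charts. Hence the presentation has length $O(\kappa)$. \qed

\section{Appendix}

{\sc Proof of Proposition \ref{prop:subsystem}.} Put $A=5K$ and $L=15K$, so that $V=H^0(L+A)$. Let $W\subset H^0(L)$ be a non-zero subspace of codimension $l$. Let $\mathfrak{j}$ be the ideal for which $\mathfrak{j}\,\omega_Z$ is the image of $\Omega^2_Z$. At a singular point it is generated by the partial derivatives of a local equation.

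Take a resolution $Z'\to Z$ on which $\mathfrak{j}$, the base ideal of $W$, and the maximal ideals of the singular points $x$ become invertible. Write them as $\mathcal{O}(-E)$, $\mathcal{O}(-F)$ and $\mathcal{O}(-G_x)$. We keep the letters $K$, $A$ and $L$ for the pull-backs. The divisors
\[
M=L-F,\qquad B=K+4A-E
\]
are free from base points. For $B$ this holds because the Jacobians of triples of sections of $A$ generate $\mathcal{O}(K+3A-E)$.

\begin{lemma}\label{lm:drop}
$L^2-M^2\le56\,l$.
\end{lemma}

\begin{proof}
Take three sections of $A$ with no common zero. Their Koszul complex shows that $H^0(jA)^{\oplus3}\to H^0((j+1)A)$ is onto for $j\ge3$. So the $28$ monomials of degree $6$ in these sections give a surjection $H^0(L)^{\oplus28}\to H^0(3L)$. Hence $h^0(3L)-h^0(3L-F)\le28l$. Multiplying by a general section of $L-K$, we get
\begin{equation}\label{eq:codim}
h^0(K+2L)-h^0(K+L+M)\le28l .
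\end{equation}

A general member of $|M|$ is a disjoint union of smooth moving curves $D_i$. Put $n_i=(K+L+M)D_i$. Since $K_{Z'}-K$ is effective, $2g(D_i)-2\ge(K+M)D_i$. Also $LD_i\ge2$. The Riemann--Roch theorem in the non-special case, and Clifford's theorem in the special case, give
\[
h^0(D_i,K+L+M)\le\tfrac12(n_i+LD_i).
\]
Therefore $h^0(K+L+M)-h^0(K+L)\le\frac12(K+2L+M)M$. On the other hand $h^0(K+2L)-h^0(K+L)=\frac12(K+3L)L$. Subtracting and using (\ref{eq:codim}), we obtain $56l\ge(K+2L)F+L^2-M^2$.
\end{proof}

As $L^2-M^2=LF+MF$, both $KF$ and $MF$ are $O(l)$.

\begin{lemma}\label{lm:polar}
$BF=O(l)$, and the base locus of $W$ contains at most $BF$ singular points.
\end{lemma}

\begin{proof}
The number $BG_x$ is the order of $\mathfrak{j}$ along a general hyperplane section through $x$. A rational double point has an equation $w^2=g(a,b)$ with $g$ of multiplicity $2$ or $3$, and $w\in\mathfrak{j}$. So $1\le BG_x\le3$. If $x$ is a base point of $W$, then $F\ge G_x$. This proves the second assertion.

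Write $F=F_0+F_1$, where $F_0$ is the pull-back, with rational coefficients, of the image of $F$ in $Z$. Then $BF_0=21KF=O(l)$. The divisor $F_1$ is exceptional, and $F_1\Gamma=-M\Gamma\le0$ for each exceptional curve $\Gamma$. So $0\le F_1\le F$. Curves over smooth points have degree zero on $B$.

Let $F_x$ be the part of $F_1$ over a singular point $x$. Let $a_x$ be the largest ratio of the coefficients of $F_x$ and $G_x$ along a curve $\Gamma$ over $x$ with $M\Gamma>0$, or zero if there is none. Then $a_x\le MF_x$.

Write $F_x-a_xG_x=P-P'$, with $P$ and $P'$ effective and without common components. Each component $\Gamma$ of $P$ has $M\Gamma=0$, so $(P-P')\Gamma=-a_xG_x\Gamma\ge0$. Thus $P^2\ge0$, and $P=0$ by negative definiteness. Therefore $BF_1\le3\sum a_x\le3MF=O(l)$.
\end{proof}

Now let $V'\subset V$ have codimension $k$. By general projection, there is a subspace $U\subset H^0(A)$ of dimension at most $6$ that embeds $Z$. Put
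\[
W=\{w\in H^0(L):wU\subset V'\}.
\]
Its codimension $l$ is at most $6k$. The hyperplane class of $\hat Z$ pulls back to $K+4(L+A)-E=4L+B$, so $\deg\hat Z\le81^2\kappa$. If $W=0$, then $6k\ge h^0(L)\ge105\kappa$, and both assertions are trivial.

Assume that $W\ne0$. The base locus of $V'$ lies in that of $W$, so ii) follows from Lemma \ref{lm:polar}. For $w\in W$ and $u_i\in U$, the image of $V'\otimes\Lambda^3V'$ contains
\[
wu_0\,\Jac(wu_1,wu_2,wu_3)=w^4u_0\,\Jac(u_1,u_2,u_3).
\]
These sections generate $\mathcal{O}(4M+B)$. They define a birational morphism, because their ratios include those of $U$. So their products of degree $j$ span a space of dimension $(4M+B)^2j^2/2+o(j^2)$. By Lemmas \ref{lm:drop} and \ref{lm:polar},
\[
(4L+B)^2-(4M+B)^2=16(L^2-M^2)+8BF=O(k).
\]
This proves i). \qed

\end{document}
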